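\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1.15in]{geometry}
\usepackage{amsfonts,amssymb,amsmath,enumerate,hyperref}
\numberwithin{equation}{section}
\DeclareMathOperator{\E}{\mathbb{E}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\def\C{\mathbb{C}}
\def\R{\mathbb{R}}
\def\P{\mathbb{P}}
\def\D{\mathbb{D}}
\def\cA{\mathcal{A}}
\def\cE{\mathcal{E}}
\def\cF{\mathcal{F}}
\def\cI{\mathcal{I}}
\def\cK{\mathcal{K}}
\def\cN{\mathcal{N}}
\def\cQ{\mathcal{Q}}
\def\cV{\mathcal{V}}
\def\cX{\mathcal{X}}
\def\cZ{\mathcal{Z}}
\def\e{\varepsilon}
\def\s{\sigma}
\def\HS{\mathrm{HS}}
\def\tR{\widetilde{R}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title[Optimal delocalization and the Gumbel law]{Optimal delocalization and the Gumbel law for eigenvectors of random matrices with independent entries}
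\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{60B20}

\begin{document}

\begin{abstract}
Let $G$ be an $n\times n$ matrix with independent centered sub-gaussian entries whose variances are bounded below. We show that with high probability every coordinate of every unit eigenvector of $G$ is $O(\sqrt{\log n/n})$, as Rudelson and Vershynin predicted. For identically distributed entries, a finite fourth moment is enough. For complex i.i.d.\ entries with all moments finite, we find the exact constant and the fluctuations: the maximum of $n\|v\|_\infty^2-2\log n$ over all unit eigenvectors $v$ converges to the Gumbel law.
\end{abstract}

\maketitle

\section{Introduction}

This paper determines how large a coordinate of an eigenvector of a non-Hermitian random matrix can be. For an $n\times n$ matrix $G$, put
$$
M_n=n\cdot\max\big\{\|v\|_\infty^2:\ v\text{ is a unit eigenvector of }G\big\}.
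$$
If $G$ has independent standard complex normal entries, each unit eigenvector is uniform on the sphere, up to a phase. The $n^2$ numbers $n|v_i|^2$ are then nearly exponential. This suggests that $M_n$ is of order $\log n$, and more precisely that $M_n-2\log n$ has a Gumbel limit.

For Hermitian Wigner matrices, delocalization goes back to Erd\H{o}s, Schlein and Yau \cite{ESY}. The optimal order was obtained by Vu and Wang \cite{VW} in the bulk, and sharp constants by Benigni and Lopatto \cite{BL}. Osman \cite{O2} recently proved the Gumbel law for the largest entry of the eigenbasis of a complex Wigner matrix.

The first non-Hermitian result is due to Rudelson and Vershynin \cite{RV}. For independent sub-gaussian entries with variances bounded below, they showed that unit eigenvectors satisfy $\|v\|_\infty\le Ct^{3/2}\log^{9/2}n/\sqrt n$ with probability $1-n^{1-t}$, and they predicted that $9/2$ can be lowered to $1/2$. Local laws for variance profiles give the bound $n^{-1/2+\e}$, see \cite{AEK}. For i.i.d.\ entries, Nguyen and Vu \cite{NV} reached the optimal order for eigenvalues very close to the origin. Cipolloni and Landon \cite{CL} reached it in the whole spectrum, and in any fixed basis, for i.i.d.\ entries with all moments finite. They left open the value of the constant and its dependence on the exceptional probability. Finitely many coordinates of bulk eigenvectors are known to be asymptotically Gaussian \cite{DYYY,O1}, but this does not control the maximum.

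Our first result proves the prediction of \cite{RV} in its original generality. It covers approximate eigenvectors as well.

\begin{theorem}[Optimal delocalization, sub-gaussian]\label{thm: main}
Let $G$ be an $n\times n$ real matrix with independent entries such that $\E G_{ij}=0$, $\E G_{ij}^2\ge1$ and $\|G_{ij}\|_{\psi_2}\le K$. Let $t\ge1$. With probability at least $1-n^{-t}$,
\begin{equation}\label{eq: main}
\|v\|_\infty^2\le C\Big(\frac{t\log n}{n}\|v\|_2^2+\frac{\|v\|_2\,\|Gv-zv\|_2}{\sqrt n}\Big)
\quad\text{for all }v\in\C^n,\ z\in\C.
\end{equation}
In particular $M_n\le Ct\log n$. Here $C=C(K)$. The same holds for complex entries whose real and imaginary parts are independent and satisfy these conditions.
\end{theorem}

\begin{remark}[Sharpness]
A unit vector with $\|Gv-zv\|_2\le s/\sqrt n$ thus has $\|v\|_\infty\le C\sqrt{(t\log n+s)/n}$. For the complex Gaussian matrix, neither term can be improved. A coordinate of an eigenvector has the tail $\P\{n|v_1|^2\ge y\}=(1-y/n)^{n-1}$. Also, for $\log n\le s\le n$, the right singular vectors of $G$ with singular values below $s/\sqrt n$ span a uniformly random subspace of dimension $\asymp s$, and this subspace contains a unit vector with $|v_1|^2\asymp s/n$.
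\end{remark}

The tail assumption can be weakened considerably.

\begin{theorem}[Optimal delocalization, four moments]\label{thm: four}
Let $G$ have independent complex entries with $\E G_{ij}=0$, $\E|G_{ij}|^2\ge1$ and $\E|G_{ij}|^4\le K^4$. Let $t\ge1$. Then \eqref{eq: main} holds with probability at least
$$
1-n^{-t}-\P\Big\{\max_{i,j}|G_{ij}|>c\sqrt n\Big\}.
$$
Here $C,c>0$ depend only on $K$ and $t$.
\end{theorem}

The last probability tends to zero for i.i.d.\ entries with a finite fourth moment, and for independent entries with bounded moments of order $4+\e$.

For i.i.d.\ entries we go beyond the order of magnitude. No moments beyond the second have to match the Gaussian ones.

\begin{theorem}[Gumbel law]\label{thm: gumbel}
Let the entries of $G$ be independent copies of a complex random variable $\xi$ with all moments finite, whose real and imaginary parts are independent with mean $0$ and variance $1/2$. Fix $C_0>0$ and let $-C_0\le x=x_n\le C_0\log n$. Then, as $n\to\infty$,
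$$
\P\{M_n\ge2\log n+x\}=(1+o(1))\big(1-\exp(-e^{-x})\big).
$$
In particular $M_n-2\log n$ converges to the Gumbel law, and for every $D>0$,
$$
\P\{M_n\ge(2+D)\log n\}=(1+o(1))\,n^{-D}.
$$
\end{theorem}

\begin{theorem}[An explicit constant for real matrices]\label{thm: real}
Let the entries of $G$ be independent copies of a real random variable $\xi$ with mean $0$, variance $1$ and all moments finite. For all $D\ge0$ and $\e>0$,
$$
\P\{M_n\ge(4+2D+\e)\log n\}=o(n^{-D}).
$$
\end{theorem}

\begin{remark}[What remains open]
We do not obtain the sharp constant for real matrices. Only about $\sqrt n$ eigenvectors of a real Gaussian matrix are real, so we expect $3$ in place of $4$. Unlike \cite{CL}, we treat only the coordinate basis.
\end{remark}

\subsection{Outline of the argument}

As in proofs of local laws, we study the matrix $R=\eta^2(\eta^2+A^*A)^{-1}$, where $A=G-z$. It is a smoothed projection onto the approximate kernel of $A$. We follow the principle of \cite{RV} that coordinates can be compared with each other even when their size is unknown. One Schur complement shows that all $R_{ii}$ agree up to a constant factor as soon as $\tr R\gtrsim\log n$. So $R_{ii}\asymp\tr R/n$, and we obtain \eqref{eq: main} by choosing $\eta$ with $\tr R\asymp t\log n$.

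For the Gumbel law, note that a few rows and columns of $G$ can be made Gaussian with little effect on $R$. After this change we may rotate them. So a coordinate vector $e_i$ can be replaced by a random unit vector $u$ on a small random support. Given $G$, the numbers $\sqrt n\ip uv$ are essentially Gaussian, and it remains to understand the geometry of the set of eigenvectors $v$. We need two facts. First, approximate eigenvectors lie close to true ones, apart from a set of small metric entropy. This comes from viewing $R$ as a rational curve of degree $n$ in the variable $z$. Second, most eigenvectors are well separated from each other. This comes from an integration by parts.

Section~\ref{s: prelim} collects basic facts, and Section~\ref{s: optimal} proves Theorems~\ref{thm: main} and~\ref{thm: four}. Section~\ref{s: directions} passes to random directions. The two geometric facts are established in Sections~\ref{s: pseudo} and~\ref{s: angles}. In Section~\ref{s: proof} we deduce Theorems~\ref{thm: gumbel} and~\ref{thm: real}.

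\section{Notation and preliminaries}\label{s: prelim}

We write $\|B\|$, $\|B\|_\HS$ and $\|B\|_{\max}$ for the operator norm, the Hilbert--Schmidt norm and the largest modulus of an entry of $B$. The singular values of $A=G-z$ are listed in \emph{increasing} order, $\s_1(z)\le\dots\le\s_n(z)$. For $\eta>0$ let
$$
\cA=\begin{pmatrix}0&A\\-A^*&0\end{pmatrix},\qquad
H=H(z,\eta)=(I+\cA/\eta)^{-1}=\begin{pmatrix}\tR&-T\\T^*&R\end{pmatrix},
$$
where $R=\eta^2(\eta^2+A^*A)^{-1}$, $\tR=\eta^2(\eta^2+AA^*)^{-1}$ and $T=AR/\eta$. We omit arguments that are clear from the context.

\begin{lemma}[Basic properties]\label{lem: basic}
Let $\eta\le\eta'$ and $\theta=\eta/\eta'$.
\begin{enumerate}[(i)]
\item $H^*H=HH^*=\diag(\tR,R)$. Hence $\|H\|\le1$, $\|He_a\|_2^2=H_{aa}$, $TT^*\preceq\tR$, and $\|H\|_\HS^2=2\tr R=2\tr\tR$.
\item $\theta^2R(\eta')\preceq R(\eta)\preceq R(\eta')$, and likewise for $\tR$. Moreover,
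$$
\|H(\eta)\|_{\max}\le\theta\|H(\eta')\|_{\max}+(1-\theta)\max_aH_{aa}(\eta')\le\|H(\eta')\|_{\max}.
$$
\item $\|H(z,\eta)-H(z',\eta)\|\le|z-z'|/\eta$, and
$$
\|H(z,\eta)-H(z',\eta)\|_\HS\le\theta^{-1}\|H(z,\eta')-H(z',\eta')\|_\HS.
$$
\item Let $P$ project onto the right singular vectors for $\s_1,\dots,\s_j$, where $j\ge0$. If $\s_j\le\eta$, then $P\preceq2R(\eta)$. If $\s_{j+1}\ge\eta'$, then $R(\eta)\preceq P+2\theta^2R(\eta')$.
\end{enumerate}
\end{lemma}

\begin{proof}
Parts (i), (iv) and the first claim in (ii) follow from the singular value decomposition. The second claim in (ii) follows from $H(\eta)=\theta H(\eta')+(1-\theta)H(\eta)H(\eta')$ and the Cauchy--Schwarz inequality. For (iii), use the resolvent identity, and note that $H(\eta)$ is $H(\eta')$ times the commuting contraction $(I+\cA/\eta')(I+\cA/\eta)^{-1}$.
\end{proof}

Let $J\subset[n]$. A prime on $G,A,H,R,\tR,T$ refers to the minor of $G$ with the rows and columns in $J$ removed. We pad $H'$ with zeros when necessary. Let $X$ and $Y$ be the $J^c\times J$ blocks of $G$ and $G^*$, and let the subscript $[J]$ denote the principal block with indices $J\cup(n+J)$. Listing these indices first, Schur's formula reads
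\begin{gather}
H_{[J]}=\eta\big(\eta+\cA_{[J]}+\eta^{-1}\cX^*H'\cX\big)^{-1},\qquad
\cX=\begin{pmatrix}0&X\\-Y&0\end{pmatrix},\label{eq: schur1}\\
H=H'+\begin{pmatrix}I\\-H'\cX/\eta\end{pmatrix}H_{[J]}\begin{pmatrix}I&\cX^*H'/\eta\end{pmatrix}.\label{eq: schur2}
\end{gather}
If $|J|=1$, interlacing gives $|\tr R-\tr R'|\le2$.

We use two known concentration inequalities.

\begin{theorem}[Concentration of norms]\label{thm: conc}
Let $B$ be a fixed matrix, let $X$ have independent centered coordinates, and let $\tau\ge1$. Each of the following holds with probability at least $1-2e^{-\tau}$.
\begin{enumerate}[(i)]
\item If the $X_j$ are distributed like the entries in Theorem~\ref{thm: main}, then
$$
\big|\|BX\|_2-(\E\|BX\|_2^2)^{1/2}\big|\le C(K)\sqrt\tau\,\|B\|.
$$
\item If $|X_j|\le b$ and $\E|X_j|^2\le K^2$, then
$$
\big|\|BX\|_2-\E\|BX\|_2\big|\le\tfrac12\E\|BX\|_2+C\big(K\sqrt\tau\,\|B\|+b\tau\max_j\|Be_j\|_2\big).
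$$
\end{enumerate}
\end{theorem}

Part (i) follows from the Hanson--Wright inequality \cite{RVHW}. Part (ii) is Talagrand's inequality for empirical processes, see \cite[Theorem~4]{Ma}. Integrating the tail in (ii) gives
\begin{equation}\label{eq: L1L2}
(\E\|BX\|_2^2)^{1/2}\le\tfrac32\E\|BX\|_2+C\big(K\|B\|+b\max_j\|Be_j\|_2\big).
\end{equation}

\section{Delocalization of optimal order}\label{s: optimal}

Fix $K_1,\tau\ge1$ and $\e\in(0,1)$. Call a vector $X$ \emph{typical} for a matrix $B$ if
$$
\tfrac16\|B\|_\HS-\Delta\le\|BX\|_2\le K_1\|B\|_\HS+\Delta,
\qquad \Delta=K_1\sqrt\tau\,\|B\|+\e\sqrt n\max_j\|Be_j\|_2 .
$$
Both Theorem~\ref{thm: main} and Theorem~\ref{thm: four} will follow from one hypothesis.

\begin{assumption}\label{ass}
The entries of $G$ are independent, and there is an event $\Omega$ on which $\|G\|_{\max}\le\e\sqrt n$ and which has the following property. Let $X$ be a column of $G$ or $G^*$ with the diagonal entry removed, and let $B$ be independent of $X$. Then $\P(\Omega\cap\{X\text{ is not typical for }B\})\le2e^{-\tau}$.
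\end{assumption}

\begin{proposition}[Entries of $H$]\label{prop: entries}
There are $\e_0,C>0$ depending only on $K_1$ such that, under Assumption~\ref{ass} with $\e\le\e_0$, with probability at least $\P(\Omega)-n^{12}e^{-\tau}$,
\begin{equation}\label{eq: entries}
\|H(z,\eta)\|_{\max}\le C\Big(\frac\tau n+\frac\eta{\sqrt n}\Big)\quad\text{for all }z\in\C,\ \eta>0.
\end{equation}
\end{proposition}

\begin{proof}
We use induction over dyadic values of $\eta$, a device familiar from local laws (see e.g.\ \cite{BKY}). We first choose a constant $\Gamma\ge2$, and then a large $C_1$ and a small $\e_0$. Until Step~3, the constants in $C$, $c$ and $\asymp$ depend on $K_1$ but not on $\Gamma$. Since $\|H\|\le1$, we may assume that $C_1\tau\le n/2$.

\emph{Step 1: the good event.} Let $z$ run over an $n^{-2}$-net of the disc $|z|\le n^2$, let $\eta$ run over those numbers $2n^2,n^2,n^2/2,\dots$ that are at least $n^{-1/2}$, and let $J=\{i\}$ with $i\in[n]$. Split the columns of $H'$ into halves, $H'e_a=(p_a,q_a)$. By the union bound, with the stated probability $\Omega$ holds and, for all these parameters,
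\begin{itemize}
\item $X$ is typical for $(\tR')^{1/2}$ and for all $p_a^*/\eta$;
\item $Y$ is typical for $(R')^{1/2}$, for all $q_a^*/\eta$, and for $X^*T'/\eta$.
\end{itemize}
We work on this event and fix $z$ in the net.

\emph{Step 2: induction.} Put $\nu=\nu(\eta)=\tr R(\eta)$. We claim that, as long as $\nu\ge C_1\tau$,
\begin{equation}\label{eq: ind}
\max_aM_{aa}\le\Gamma\nu/n\quad\text{and}\quad\|M\|_{\max}\le\Gamma\eta/\sqrt n
\end{equation}
for $M=H$ and for each of the $n$ matrices $M=H'$. This is clear for $\eta=2n^2\ge\|A\|$, where $\nu\ge n/2$. Suppose it holds at $2\eta$, and $\nu(\eta)\ge C_1\tau$. By Lemma~\ref{lem: basic}(ii), \eqref{eq: ind} holds at $\eta$ with $4\Gamma$ in place of $\Gamma$. In particular $\nu\le4\Gamma\eta\sqrt n$, so $\eta\ge n^{-1/2}$ and Step~1 applies.

For $B=(\tR')^{1/2}$ and $B=(R')^{1/2}$ we have $\Delta\le K_1\sqrt\tau+2\e\sqrt{\Gamma\nu}\le\sqrt\nu/20$. Therefore
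\begin{equation}\label{eq: quad}
X^*\tR'X\asymp\nu,\qquad Y^*R'Y\asymp\nu .
\end{equation}
The rows $p_a^*/\eta$ and $q_a^*/\eta$ have entries at most $4\Gamma/\sqrt n$ and norms at most $\sqrt{4\Gamma\nu/n}/\eta\le8\Gamma^{3/2}/\sqrt\nu$. So the vector
$$
\gamma(a):=\eta^{-1}\cX^*H'e_a=\eta^{-1}(-Y^*q_a,\,X^*p_a)
$$
satisfies $\|\gamma(a)\|_\infty\le16K_1\Gamma^{3/2}C_1^{-1/2}+4\e\Gamma\le1$. Up to sign, the entries of $X^*T'/\eta$ are among the numbers $\gamma_2(a)$. Also $\|X^*T'\|_2^2\le X^*\tR'X\le C\nu$. Typicality of $Y$ now gives $|X^*T'Y|/\eta\le C\nu/\eta+\e\sqrt n$.

Put $\kappa=\eta+\nu/\eta$. Formula \eqref{eq: schur1} becomes
$$
H_{[J]}=\eta\begin{pmatrix}\alpha&b\\-\bar b&\alpha'\end{pmatrix}^{-1}
=\frac{\eta}{\alpha\alpha'+|b|^2}\begin{pmatrix}\alpha'&-b\\\bar b&\alpha\end{pmatrix},
$$
where $\alpha=\eta+Y^*R'Y/\eta$, $\alpha'=\eta+X^*\tR'X/\eta$ and $b=G_{ii}-z-Y^*T'^*X/\eta$. We have shown that
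$$
\alpha\asymp\alpha'\asymp\kappa,\qquad|b+z|\le C\kappa+2\e\sqrt n .
$$
Thus $R_{ii}\ge c\nu/(\kappa^2+|z|^2+\e^2n)$. Summing over $i$ and taking $\e_0$ small, we get $\kappa^2+|z|^2\ge cn$. The error $\e\sqrt n$ can therefore be absorbed, and $\alpha\alpha'+|b|^2\asymp\kappa^2+|z|^2$.

Consequently every diagonal entry of $H$ is comparable to $\eta\kappa/(\kappa^2+|z|^2)$, a number that does not depend on $i$. Since these entries sum to $2\nu$,
$$
\max_aH_{aa}\le C_2\nu/n,\qquad\|H_{[J]}\|\le C_2\eta/\sqrt n,
$$
with $C_2=C_2(K_1)\ge1$. By \eqref{eq: schur2}, for $a\notin\{i,n+i\}$,
$$
He_a=H'e_a+\gamma_1(a)He_i+\gamma_2(a)He_{n+i}.
$$
Coordinates $i$ and $n+i$ of this identity give $\|H\|_{\max}\le2C_2\eta/\sqrt n$. The same identity then gives $\|H'\|_{\max}\le3\|H\|_{\max}$ and $\|H'e_a\|_2\le3\max_{a'}\|He_{a'}\|_2$. This proves \eqref{eq: ind} with $\Gamma=9C_2$.

\emph{Step 3: conclusion.} Let $\eta_*$ be the last dyadic scale with $\nu\ge C_1\tau$. Then $\nu(\eta_*)\le4C_1\tau$. Lemma~\ref{lem: basic}(ii) and \eqref{eq: ind} give $\|H(\eta)\|_{\max}\le2\Gamma\eta/\sqrt n$ for $\eta\ge\eta_*$, and $\|H(\eta)\|_{\max}\le\Gamma\eta/\sqrt n+4\Gamma C_1\tau/n$ for $\eta\le\eta_*$. We pass from the net to the disc by Lemma~\ref{lem: basic}(iii) when $\eta\ge n^{-1/2}$, and to smaller $\eta$ by monotonicity. Finally, if $|z|>n^2$, then $\s_1(z)\ge\sqrt n$ and $\|H\|\le\eta/\sqrt n$.
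\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm: main} and~\ref{thm: four}]
By the Cauchy--Schwarz inequality,
$$
|v_i|^2\le R_{ii}\cdot v^*R^{-1}v=R_{ii}\big(\|v\|_2^2+\eta^{-2}\|Av\|_2^2\big).
$$
Take $\eta=\|Av\|_2/\|v\|_2$, or let $\eta\to0$ if $Av=0$. Then \eqref{eq: entries} with $\tau=(t+13)\log n$ implies \eqref{eq: main}. It remains to check Assumption~\ref{ass} with $\e=\e_0$.

In the sub-gaussian case take $\Omega=\{\|G\|_{\max}\le\e_0\sqrt n\}$ and apply Theorem~\ref{thm: conc}(i). We may assume that $\tau\le cn$, since otherwise \eqref{eq: main} is trivial. Then $\P(\Omega^c)\le4n^2e^{-\tau}$, which suffices.

Under four moments we may assume that $n\ge n_0(K,t)$. Let $m=\lceil3t\rceil+7$ and $c=\e_0/(3m)$. Let $\Omega$ be the event that $\|G\|_{\max}\le c\sqrt n$ and no row or column has $m$ entries of modulus above $n^{1/3}$. The second condition fails with probability at most $2n(K^4n^{-1/3})^m\le n^{-t-1}$. Let $\bar X$ be obtained by truncating the coordinates of $X$ at $n^{1/3}$ and centering them. Their variances lie in $[1/4,K^2]$, and on $\Omega$,
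$$
\|X-\bar X\|_1\le mc\sqrt n+K^4\le\e_0\sqrt n/2 .
$$
Hence $\|B(X-\bar X)\|_2\le\frac12\e_0\sqrt n\max_j\|Be_j\|_2$. Now apply Theorem~\ref{thm: conc}(ii) and \eqref{eq: L1L2} to $\bar X$, noting that $n^{1/3}\tau=o(\sqrt n)$.
\end{proof}

\begin{remark}[Sparse matrices]
By Theorem~\ref{thm: conc}(ii), Assumption~\ref{ass} also holds for independent centered entries with variances in $[1,K^2]$ that are bounded by $c\sqrt n/(t\log n)$. So \eqref{eq: main} holds for normalized centered Bernoulli$(p)$ matrices with $np(1-p)\ge Ct^2\log^2n$.
\end{remark}

\section{Reducing coordinates to random directions}\label{s: directions}

From now on $\xi$ is as in Theorem~\ref{thm: real} (put $\beta=1$) or Theorem~\ref{thm: gumbel} (put $\beta=2$), and $n$ is large. Gaussian variables and test vectors $u$ are real if $\beta=1$ and complex if $\beta=2$. A random matrix is \emph{admissible} if its entries are independent and each is distributed as $\xi$, as $-\xi$, or as a standard Gaussian. We set
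$$
\ell=\log^2n,\quad\rho=n^{-1/200},\quad\eta_j=\rho^jn^{-1/2},\quad k=\lceil\rho^{-4}\rceil,\quad\D=\{|z|\le5\sqrt n\}.
$$
The letter $L$ denotes $\log^Cn$, where $C$ may change from line to line and may depend on fixed parameters. A quantity is \emph{negligible} if it is $O(n^{-D})$ for every $D$. An event holds with overwhelming probability (w.o.p.) if its complement has negligible probability.

Let $\cK$ be the set of matrices of norm at most $4\sqrt n$ for which $\|H(z,\eta)\|_{\max}\le\ell/n$ for all $z\in\C$ and $\eta\le\eta_0$. On $\cK$ we have $\tr R\le\ell$ for such $\eta$. By Lemma~\ref{lem: basic}(iv), singular vectors with singular values at most $\eta_0$ then satisfy $\|w\|_\infty^2\le2\ell/n$, and
\begin{equation}\label{eq: trace small}
\tr R(z,\eta)\le2\ell(\eta/\eta')^2\quad\text{if }\eta\le\eta'\le\eta_0\text{ and }\s_1(z)\ge\eta'.
\end{equation}

\subsection{Replacing one entry}

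Let $G$ be admissible. Section~\ref{s: optimal} shows that w.o.p.\ $\|H(z,\eta_0)\|_{\max}\le\ell/(2n)$ for all $z$. Also w.o.p.\ $\|G\|_{\max}\le1/\rho$ and $\|G\|\le3\sqrt n$; the last bound is standard, see e.g.\ \cite{BvH}. Fix $(i,j)$, and let $G^y$ be $G$ with the entry $G_{ij}$ replaced by $y$. By the resolvent identity and Lemma~\ref{lem: basic}(ii), w.o.p.\ $G^y\in\cK$ for all $|y|\le1/\rho$.

We write $\partial^p$ for any partial derivative of order $p$ in the real and imaginary parts of the entries, and $\partial_{ij}$ for the holomorphic (Wirtinger) derivative in the entry $(i,j)$. Let $h$ be a function of the matrix which, together with its first three derivatives, is bounded by a power of $n$. Let $[h]$ be the supremum of the third derivatives of $y\mapsto h(G^y)$ over $|y|\le1/\rho$ if all these $G^y$ lie in $\cK$, and zero otherwise. It is independent of $G_{ij}$. Taylor expansion at $y=0$ gives two formulas, both valid up to negligible errors. If $\widehat G$ is admissible and differs in law from $G$ only in the entry $(i,j)$, then
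\begin{equation}\label{eq: swap}
|\E h(G)-\E h(\widehat G)|\le C\E[h].
\end{equation}
If $\beta=2$, then, since $\E G_{ij}^2=0$,
\begin{equation}\label{eq: stein}
\E\overline{G_{ij}}\,h(G)=\E\partial_{ij}h(G)+\sum c\,\E\partial^2h(G)+O(\E[h]).
\end{equation}
The sum is over the second derivatives in the entry $(i,j)$, with bounded deterministic coefficients.

\subsection{Approximate rotation invariance}

For a unit vector $u$, put
$$
f_u(z)=n\,u^*R(z,\eta_6)u,\qquad\mathbf x_u(z)=\big(\tr R(z,\eta_8),\ \tr R(z,\eta_6),\ f_u(z)\big).
$$
A \emph{box} $\cQ\subset\R^3$ is a product of closed intervals, possibly unbounded. Let $\cQ^+$ be its $\rho$-neighborhood in the sup-norm, and define the event
$$
\cE_G(u,\cQ)=\{\exists z\in\D:\ \mathbf x_u(z)\in\cQ\}.
$$

\begin{proposition}[Invariance]\label{prop: invariance}
Fix $m$ and $D$. Let $G$ and $\widetilde G$ be admissible matrices whose entries have the same laws outside $k$ rows and columns. Let $(u_a)_{a\le m}$ and $(\tilde u_a)_{a\le m}$ be orthonormal systems of vectors, each vector having at most $k$ nonzero coordinates. Then, uniformly in these vectors and in the boxes $\cQ_a$,
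$$
\P\Big(\bigcap_a\cE_G(u_a,\cQ_a)\Big)\le(1+o(1))\,\P\Big(\bigcap_a\cE_{\widetilde G}(\tilde u_a,\cQ_a^+)\Big)+O(n^{-D}).
$$
The same holds if $\D$ is replaced by one of its points in the definition of $\cE$.
\end{proposition}

\begin{proof}
Let $I$ consist of the exceptional indices and the supports of all the vectors, so $|I|\le Ck$. Let $\widehat G$ be $G$ with the rows and columns in $I$ replaced by independent Gaussian ones. Its law is invariant under conjugation by unitary matrices acting on $\C^I$ (orthogonal ones if $\beta=1$). One such matrix maps $(u_a)$ to $(\tilde u_a)$. So it suffices to prove the inequality with $\tilde u_a=u_a$ and enlargement $\rho/2$, for two admissible matrices that differ in law in $N\le Cnk$ entries. We apply this to the pair $G,\widehat G$, and then to the pair $\widehat G,\widetilde G$.

Let $G_0,\dots,G_N$ interpolate between the two matrices one entry at a time. On $\cK$, for $\eta_8\le\eta\le\eta_0$, the formula $\partial H=-\eta^{-1}H(\partial\cA)H$ gives $|\partial^pH_{ab}|\le(L/n)(\rho^{-8}n^{-1/2})^p$. Since $\|u_a\|_1^2\le k$,
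$$
\|\partial^p\mathbf x_{u_a}(z)\|_\infty\le Lk\,(\rho^{-8}n^{-1/2})^p .
$$
Write $\cQ_a=\{\max_q\varphi_{a,q}\le0\}$, where each $\varphi_{a,q}$ is plus or minus a coordinate, plus a constant. Consider $\max_a\min_z\max_q\varphi_{a,q}(\mathbf x_{u_a}(z))$, where $z$ runs over an $n^{-4}$-net of $\D$. Put $\tau=\rho/\ell$. Replace each maximum of numbers $y_i$ by $(\tau/\ell)\log\sum_ie^{\ell y_i/\tau}$, and each minimum likewise. This changes the quantity by $o(\tau)$; call the result $\Xi$. The maps $\mathbf x_u$ are $n^2$-Lipschitz in $z$. Hence $\bigcap_a\cE(u_a,\cQ_a)$ implies $\Xi\le\tau$, while $\Xi\le C\tau$ implies the corresponding event for the boxes enlarged by $\rho/2$.

Let $h=\phi(\Xi)$, where $\phi$ decreases smoothly from $1$ to $0$ on $[\gamma,\gamma+\tau]$. By the chain rule, $|\partial^3h|\le L(\rho^{-13}n^{-1/2})^3$ on $\cK$. Moving one entry within $|y|\le1/\rho$ changes $\Xi$ by less than $\tau$, as long as the matrix stays in $\cK$. So, up to a negligible error, $\E[h]\le L\rho^{-39}n^{-3/2}q(\gamma+2\tau)$, where $q(\gamma)=\max_j\P\{\Xi(G_j)\le\gamma\}$. Since $NL\rho^{-39}n^{-3/2}=o(n^{-1/4})$, summing \eqref{eq: swap} gives
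$$
q(\gamma)\le\P\{\Xi(G_N)\le\gamma+\tau\}+n^{-1/4}q(\gamma+2\tau)+O(n^{-D}).
$$
Iterate this $\lceil4D\rceil$ times, starting from $\gamma=\tau$.
\end{proof}

The last iteration, which preserves small probabilities, follows \cite{LLM,EX}; it is also used in \cite{O2}.

\section{Geometry of the pseudospectrum}\label{s: pseudo}

We begin with a deterministic bound. Its proof uses the tensor power argument for the rank of a perturbed identity matrix, cf.\ \cite{Al}.

\begin{lemma}[Covering the curve]\label{lem: cover}
For any square matrix of size at most $n$, any $\eta>0$ and any $\delta\in(0,1/2)$, the disc $\D$ has a $\delta$-net of cardinality at most $Cn\delta^{-2}\log(n/\delta)$ in the metric
$$
\|H(z,\eta)-H(z',\eta)\|_\HS+|z-z'|/\sqrt n .
$$
\end{lemma}

\begin{proof}
The orthogonal projection onto the graph of $A/\eta$ is $\left(\begin{smallmatrix}R&T^*\\T&I-\tR\end{smallmatrix}\right)$. Hence $\|H(z)-H(z')\|_\HS^2=2\sum_j\sin^2\vartheta_j$, where $\vartheta_j$ are the principal angles between the two graphs. The vector
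$$
p(z)=(1,z/\sqrt n)\otimes\bigwedge_j(e_j,Ae_j/\eta)
$$
is a polynomial in $z$ of degree at most $n+1$. Let $\hat p=p/\|p\|_2$. The wedge factor contributes $\prod_j\cos^2\vartheta_j$ to $|\ip{\hat p(z)}{\hat p(z')}|^2$, and the first factor contributes at most $\exp(-c|z-z'|^2/n)$.

So if $z_1,\dots,z_N$ are $\delta$-separated, then $|\ip{\hat p(z_i)}{\hat p(z_j)}|^2\le e^{-c\delta^2}$ for $i\ne j$. Let $q=\lceil\log N/(c\delta^2)\rceil$. The Gram matrix of the vectors $\hat p(z_i)^{\otimes q}$ has trace $N$ and squared Hilbert--Schmidt norm at most $2N$. Its rank is therefore at least $N/2$. But these vectors lie in the span of the coefficients of $p^{\otimes q}$. Thus $N/2\le q(n+1)+1$, which gives the claim.
\end{proof}

For the rest of this section we work with the matrix $G^\circ$ obtained from the i.i.d.\ matrix by making the rows and columns in $J=\{1,\dots,\lceil\log^3n\rceil\}$ Gaussian. W.o.p.\ its minor $G'$ satisfies $\tr R'(z,\eta_0)\le\ell$ for all $z$. We condition on such a minor. By the Hanson--Wright inequality, for a fixed matrix $B$ and independent standard Gaussian vectors $g,g'$, w.o.p.
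\begin{equation}\label{eq: gauss}
\|Bg\|_2+|g^*Bg-\tr B|+|g^*Bg'|\le L\|B\|_\HS .
\end{equation}

\begin{lemma}[Small singular values]\label{lem: small}
Fix $j\ge1$. For $z\in\D$ and $\e\in(0,1)$, up to a negligible error,
$$
\P\{\s_j(z)\le\e\eta_0\mid G'\}\le(L\e)^{\beta j}.
$$
\end{lemma}

\begin{proof}
Let $P$ be the spectral projection of $A'A'^*$ for $[0,\eta_0^2]$. Its rank is at most $2\ell=o(|J|)$. So w.o.p.\ the Gaussian block $X$ satisfies $\|X^*Py\|_2\ge\|Py\|_2$ for all $y$, and $\|X^*\tR'(\eta_0)^{1/2}\|\le L$. The latter gives $\|X^*(I-P)y\|_2\le L\|A'^*y\|_2/\eta_0$. Since also $\|(I-P)y\|_2\le\|A'^*y\|_2/\eta_0$, we obtain
$$
\|y\|_2\le\|X^*y\|_2+L\|A'^*y\|_2/\eta_0 .
$$
Thus $B=(\eta_0X,\ A')$ satisfies $BB^*\succeq L^{-1}(\eta_0^2+A'A'^*)$, and so $\tr(BB^*)^{-1}\le L\eta_0^{-2}$.

Let $A_J$ and $A_{J^c}=(X,\ A')$ be the two blocks of rows of $A$. The matrix
$$
Z=\diag(\eta_0I_J,I)\,B^*(BB^*)^{-1}
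$$
is a right inverse of $A_{J^c}$. It has $\|Z\|_\HS\le L/\eta_0$, and its first $|J|$ rows have norm at most $L$. The rows of $G^\circ$ in $J$ are Gaussian and independent of $Z$, and $|z|\le5/\eta_0$. Hence w.o.p.\ $\|A_JZ\|\le L/\eta_0$.

We may assume that $L\e\le1/2$. If $w$ is a unit vector with $\|Aw\|_2\le\e\eta_0$, then $\tilde w=w-ZA_{J^c}w$ lies in $\ker A_{J^c}$, and $\|\tilde w-w\|_2+\|A_J\tilde w\|_2\le L\e$. Let the columns of $W$ be an orthonormal basis of $\ker A_{J^c}$. It follows that if $\s_j(z)\le\e\eta_0$, then the $|J|\times|J|$ matrix $A_JW$ has $j$ singular values below $L\e$. Delete $j-1$ of its rows. One of the remaining rows must be within $L\e$ of the span of the others, which has codimension at least $j$.

Given $A_{J^c}$, the rows of $A_JW$ are independent and have the form $gW+\mathrm{const}$. So it suffices to bound the probability that $gW_1$ falls in a given ball of radius $L\e$, where $W_1$ has $j$ orthonormal columns. For $\beta=2$ this is at most $(L\e)^{2j}$. For $\beta=1$ it is at most $(L\e)^j$, because $\operatorname{Re}(W_1W_1^*)\succeq\frac12W_1W_1^*$ has $j$ eigenvalues that are at least $1/2$.
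\end{proof}

\begin{lemma}[A net determined by the minor]\label{lem: net}
There is a set $\cN\subset\D$, determined by $G'$, with $|\cN|\le Ln\rho^{-16}$ and the following property. W.o.p., for every $z\in\D$ there is $z'\in\cN$ with $\|H(z,\eta_0)-H(z',\eta_0)\|_\HS\le L\rho^8$.
\end{lemma}

\begin{proof}
Let $\cN$ be the net of Lemma~\ref{lem: cover} for $G'$, with $\eta=\eta_0$ and $\delta=\rho^8$. By Lemma~\ref{lem: basic}(iii) and the union bound, it suffices to treat a fixed $z$. Let $z'$ be its neighbor in $\cN$ and put $B=H'(z)-H'(z')$. Then $\|B\|_\HS\le\delta$ and $\eta_0|z-z'|\le\delta$. Also $|\tr R'(z)-\tr R'(z')|\le L\delta$, since $2\tr R'=\|H'\|_\HS^2$. By \eqref{eq: gauss}, w.o.p.
$$
\|B\cX\|_\HS+\|\cX^*B\|_\HS+\|\cX^*B\cX\|_\HS\le L\delta,\qquad\|H'\cX\|_\HS+\|\cX^*H'\|_\HS\le L
$$
at both points. Put $S=\eta_0^{-2}H_{[J]}=(\eta_0^2+\eta_0\cA_{[J]}+\cX^*H'\cX)^{-1}$. On $\cK$ we have $\|S\|\le L$, so the resolvent identity gives $\|S(z)-S(z')\|\le L\delta$. By \eqref{eq: schur2},
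$$
H=H'+\begin{pmatrix}\eta_0I\\-H'\cX\end{pmatrix}S\begin{pmatrix}\eta_0I&\cX^*H'\end{pmatrix}.
$$
Each of the three factors has Hilbert--Schmidt norm at most $L$ and changes by at most $L\delta$ between $z$ and $z'$.
\end{proof}

Define
$$
d(z,z')=\|H(z,\eta_6)-H(z',\eta_6)\|_\HS,\qquad\Lambda=\{z:\s_1(z)<\ell^3\eta_8\}.
$$
Call an eigenvalue $\lambda$ \emph{regular} if $\s_2(\lambda)>\eta_5$. Recall that every component of a set $\{\s_1<\eta\}$ contains an eigenvalue. This is the maximum principle for the subharmonic function $-\log\s_1$.

\begin{proposition}[Structure of the pseudospectrum]\label{prop: structure}
The following hold for $G^\circ$.
\begin{enumerate}[(i)]
\item For every $D$ there is $j$ such that $\min_{z\in\D}\s_j(z)>\eta_5$ with probability $1-O(n^{-D})$.
\item If $\beta=2$, there is a random finite set $\cZ\subset\D$ with $\E|\cZ|\le L\rho n$ such that w.o.p.\ every point of $\Lambda$ is within $d$-distance $4\rho$ of $\cZ$ or of a regular eigenvalue.
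\end{enumerate}
\end{proposition}

\begin{proof}
(i) Apply Lemma~\ref{lem: small} with $\e=2\rho^5$ at the $O(n^3)$ points of an $\eta_5$-net of $\D$.

(ii) We work on the event of Lemma~\ref{lem: net} intersected with $\{G^\circ\in\cK\}$, and let $\cZ$ be empty otherwise. For $z$ and $z'$ as in that lemma, Lemma~\ref{lem: basic}(iii) gives $d(z,z')\le r:=L\rho^2$. It also gives $\|R(z,\eta)-R(z',\eta)\|\le1/4$ for $L\eta_8\le\eta\le\eta_0$. For such $\eta$, by Weyl's inequality, $\s_j(z)\le\eta$ implies $\s_j(z')\le2\eta$. So every point of $\Lambda$ is within $r$ of $\cN_1$, and every irregular eigenvalue is within $r$ of $\cN_2$, where
$$
\cN_1=\{z'\in\cN:\s_1(z')\le L\eta_8\},\qquad\cN_2=\{z'\in\cN:\s_2(z')\le2\eta_5\}.
$$
Since $\cN$ is determined by $G'$, Lemma~\ref{lem: small} yields
$$
\E|\cN_1|\le Ln\rho^{-16}\rho^{16}=Ln,\qquad\E|\cN_2|\le Ln\rho^{-16}\rho^{20}=Ln\rho^4 .
$$

Call $z\in\Lambda$ \emph{loose} if its component contains a point at $d$-distance more than $\rho$ from $z$. Let $\cZ_1$ be a maximal set of loose points with mutual distances above $4\rho$. For $\zeta\in\cZ_1$, by connectedness, $d(\zeta,\cdot)$ takes every value in $[0,\rho]$ on $\Lambda$. Points at distances $0,3r,6r,\dots$ from $\zeta$ have distinct neighbors in $\cN_1$. So at least $\rho/(3r)$ points of $\cN_1$ lie within $2\rho$ of $\zeta$. These sets are disjoint for different $\zeta$, hence $|\cZ_1|\le L\rho|\cN_1|$.

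Put $\cZ=\cZ_1\cup\cN_2$. A loose point is within $4\rho$ of $\cZ_1$. Any other point of $\Lambda$ is within $\rho$ of an eigenvalue, which is either regular or within $r$ of $\cN_2$.
\end{proof}

\section{Angles between eigenvectors}\label{s: angles}

In this section $G$ is the matrix of Theorem~\ref{thm: gumbel}.

\begin{proposition}[Most eigenvectors are separated]\label{prop: separated}
For every $\e>0$ there is $\delta>0$ such that for large $n$, with probability at least $1-\e$, the matrix $G$ has a family of at least $(1-\e)n$ unit eigenvectors with the following properties. Every pair in the family satisfies $|\ip v{v'}|^2\le1-\delta$, and all but $n/\delta$ pairs satisfy $|\ip v{v'}|^2\le1/25$.
\end{proposition}

Cipolloni, Erd\H{o}s and Xu \cite{CEX} proved that $|\ip v{v'}|^2\le n^{o(1)}/(1+|\lambda-\lambda'|^2)$. This says nothing about neighboring eigenvalues, so we need a different argument. In the Gaussian case, the angle between $v$ and $v'$ is governed by a normally distributed entry of the Schur form, see \cite{BZ}. We integrate by parts in the direction of that entry.

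We also need bulk universality, due to Maltsev and Osman \cite[Theorem~2.2]{MO}. It states that for fixed $|\omega|<1$, the correlation measures of the eigenvalues of $G-\omega\sqrt n$ converge vaguely to those of the infinite Ginibre process. The limiting one-point density is $1/\pi$, and the limiting two-point density is at most $1/\pi^2$.

\subsection{Isolated eigenvalues}

Fix a small $r>0$. In this section constants may depend on $r$. Let $\Gamma_z$ be the circle $|\zeta-z|=3r$. Let $\cI_z$ be the event that
\begin{itemize}
\item the disc $|\zeta-z|<10r$ contains exactly one eigenvalue $\lambda_z$, counting multiplicity;
\item $|\lambda_z-z|<r$;
\item $\s_1(\zeta)\ge\eta_6/2$ on $\Gamma_z$.
\end{itemize}

\begin{lemma}\label{lem: isolated}
For fixed $|\omega|<1$, we have $\liminf_n\P(\cI_{\omega\sqrt n})\ge r^2-100r^4$.
\end{lemma}

\begin{proof}
Let $z=\omega\sqrt n$. By Bonferroni's inequality and bulk universality, the first two conditions hold with probability at least $r^2-100r^4-o(1)$. Suppose they hold. Then $h=\log_+(\eta_6/\s_1)$ is subharmonic near the annulus $2r\le|\zeta-z|\le4r$. On $\cK$ we have $\s_1(\zeta)\ge|\det(G-\zeta)|/\|G-\zeta\|^{n-1}\ge r^n(9\sqrt n)^{1-n}$ there, so $h\le n^2$.

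For a fixed $\zeta$, the bound $\s_1(\zeta)\le\eta_6$ implies $\tr R(\zeta,\eta_6)\ge1/2$. We pass to $G^\circ$ by the one-point version of Proposition~\ref{prop: invariance}, and then use \eqref{eq: trace small} and Lemma~\ref{lem: small}. This gives $\P\{\s_1(\zeta)\le\eta_6\}\le L\rho^{12}$. So with probability $1-o(1)$, the part of the annulus where $h>0$ has area at most $\rho$. Apply the sub-mean value inequality $500$ times, on discs of radius $r/500$. We get $h\le(C\rho)^{500}n^2=o(1)$ on $\Gamma_z$.
\end{proof}

\subsection{Integration by parts}

\begin{lemma}\label{lem: pair}
Let $|z|,|z'|\le\sqrt n$ and $|z-z'|\ge9r$. On $\cI_z\cap\cI_{z'}$ put $x=|\ip v{v'}|^2$, where $v,v'$ are unit eigenvectors for $\lambda_z,\lambda_{z'}$. Then, for fixed $\delta\in(0,1/4)$ and uniformly in $z,z'$,
\begin{align*}
\P(\cI_z\cap\cI_{z'}\cap\{x\ge1/25\})&\le C|z-z'|^{-3},\\
\P(\cI_z\cap\cI_{z'}\cap\{x\ge1-\delta\})&\le C\sqrt\delta+o(1),
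\end{align*}
where $C$ does not depend on $\delta$.
\end{lemma}

\begin{proof}
\emph{Step 1: a smooth cutoff.} For a matrix $M$ let $U(\zeta)=(M-\zeta)^{-1}$ and
$$
K_z=\int_{\Gamma_z}\big(\eta_7\|U(\zeta)\|_\HS\big)^{200}\,|d\zeta| .
$$
If $K_z\le2$, then $\s_1\ge\eta_8$ on $\Gamma_z$. Indeed, $\s_1$ is $1$-Lipschitz, so otherwise $K_z\ge\eta_8(2\rho)^{-200}>2$. The identity $A^{-1}=T^*/\eta+R^{1/2}A^{-1}\tR^{1/2}$ at $\eta=\eta_0$ shows that on $\cK$,
\begin{equation}\label{eq: U}
\|U(\zeta)\|_{\max}\le(\ell/n)\big(\sqrt n+1/\s_1(\zeta)\big).
\end{equation}
In particular, $K_z(G)\le1$ when $\cI_z$ holds and $G\in\cK$.

Let $\chi$ be smooth, with $\mathbf 1_{(-\infty,1]}\le\chi\le\mathbf 1_{(-\infty,2)}$. Let $\psi(x)=1-\chi(50x)$ for the first claim, and $\psi(x)=\chi((1-x)/\delta)$ for the second. If $\Gamma_z$ and $\Gamma_{z'}$ each enclose exactly one eigenvalue of $M$, call these $\lambda$ and $\lambda'$, define $v,v',x$ accordingly, and put
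$$
F(M)=\chi(K_z)\,\chi(K_{z'})\,\chi(|\lambda-z|^2/r^2)\,\chi(|\lambda'-z'|^2/r^2)\,\psi(x).
$$
Otherwise put $F=0$. The first two factors make $F$ smooth everywhere. When $G\in\cK$, we have $F(G)=1$ on the event to be estimated. On the support of $F$ we have $x\ge1/50$ and $|\lambda-\lambda'|\ge6r$, and $\lambda,\lambda'$ are at distance at least $r$ from both circles.

\emph{Step 2: derivatives.} Let $Q=vv^*$, and write $U(\zeta)=P/(\lambda-\zeta)+S+O(|\zeta-\lambda|)$ near $\lambda$. Define $Q',P',S'$ from $\lambda'$ in the same way. First order perturbation theory gives
\begin{equation}\label{eq: pert}
\partial_{ij}\lambda=P_{ji},\qquad\partial_{ij}Q=-(I-Q)Se_ie_j^*Q .
\end{equation}
The antiholomorphic derivative of $Q$ is the adjoint of this matrix. Put $V=QQ'(I-Q)$ and $\vartheta=\rho^{-8}n^{-1/2}$.

On the intersection of $\cK$ with the support of $F$, \eqref{eq: U} gives $|\partial^qU_{ab}|\le L\vartheta^{q+1}$ on the circles. The matrices $P$ and $S$ are the integrals of $-U$ and $U/(\zeta-\lambda)$ against $d\zeta/2\pi i$ over $\Gamma_z$. Also $\|Q\|_{\max}\le\ell/n$. Induction on $q$, using \eqref{eq: pert}, gives
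$$
|\partial^q\lambda|+|\partial^qx|\le L\vartheta^q\ \ (q\ge1),\qquad|\partial^qS_{ab}|\le L\vartheta^{q+1},\qquad|\partial^qQ_{ab}|+|\partial^qV_{ab}|\le L\vartheta^q/n .
$$
Further, $|\partial^q(\eta_7^2\|U\|_\HS^2)|\le L\rho^{-2}\vartheta^q$. With H\"older's inequality, this gives $|\partial^qK_z|\le L(\rho^{-2}\vartheta)^q$. Hence, with $\theta=\rho^{-11}n^{-1/2}$, we have $|\partial^qF|\le\theta^q$ on $\cK$. For a fixed $p\ge10$, the functions $h_{ij}=V_{ij}F^p$ therefore satisfy
\begin{equation}\label{eq: h}
|\partial^qh_{ij}|\le(L/n)\,\theta^qF^{p-5}\quad\text{on }\cK,\quad0\le q\le5 .
\end{equation}
Off $\cK$, these derivatives are bounded by a power of $n$.

\emph{Step 3: the error terms.} Let $m_p$ be the maximum of $\E F^p$ over all admissible matrices. We claim that for every admissible $G$,
\begin{equation}\label{eq: ibp}
\Big|\E\tr(G^*V)F^p-\E\sum_{i,j}\partial_{ij}h_{ij}\Big|\le n^{-1/5}(m_{p-5}+n^{-2}).
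\end{equation}
Sum \eqref{eq: stein} over $i,j$. Moving one entry within $|y|\le1/\rho$ inside $\cK$ changes $F$ by at most $n^{-2/5}$. So each use of \eqref{eq: h} produces a factor $\E(F+n^{-2/5})^{p-5}\le C(m_{p-5}+n^{-2})$. Apart from this factor, the remainders contribute $Ln\theta^3$, and the second derivatives with $i=j$ contribute $L\theta^2$.

For $i\ne j$ let $\Sigma=I-2e_ie_i^*$. Then $h_{ij}(\Sigma M\Sigma)=-h_{ij}(M)$. Any second derivative $g$ of $h_{ij}$ in the entry $(i,j)$ has the same symmetry. Hence $2\E g(G)=\E g(G)-\E g(\Sigma G\Sigma)$. The matrix $\Sigma G\Sigma$ is admissible and differs in law from $G$ in at most $2n$ entries. By \eqref{eq: swap} and \eqref{eq: h}, each such term contributes $L\theta^5$, and together they contribute $Ln^2\theta^5=Ln^{-9/40}$. This proves \eqref{eq: ibp}.

\emph{Step 4: the main terms.} Since $GQ=\lambda Q$ and $GQ'=\lambda'Q'$, we have $\tr(V^*G)=(\lambda'-\lambda)x$. On the support of $F$, the difference $\lambda'-\lambda$ is within $|z-z'|/3$ of $z'-z$. Therefore
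\begin{equation}\label{eq: lhs}
|\E\tr(G^*V)F^p|\ge c|z-z'|\,\E F^p .
\end{equation}
Next, $\sum_{i,j}\partial_{ij}h_{ij}=F^p\sum_{i,j}\partial_{ij}V_{ij}+pF^{p-1}\partial_VF$, where $\partial_V=\sum_{i,j}V_{ij}\partial_{ij}$. For fixed matrices $B_1,B_2$, \eqref{eq: pert} gives
$$
\sum_{i,j}\big(B_1(\partial_{ij}Q)B_2\big)_{ij}=-\tr\big(B_1(I-Q)S\big)\tr(QB_2).
$$
We have $SQ=0$, $S'Q=Q/(\lambda-\lambda')$, $P'Q=0$ and $(I-Q)P=0$. So only the middle factor of $V$ contributes to its divergence, and
$$
\sum_{i,j}\partial_{ij}V_{ij}=\frac{(1-x)^2}{\lambda'-\lambda},\qquad\partial_V\lambda=\partial_V\lambda'=0,\qquad\partial_VQ=0,\qquad\partial_Vx=\frac{x(1-x)^2}{\lambda'-\lambda}.
$$
Finally, $\partial_VU=-UVU=-VU/(\lambda-\zeta)$ and $\|V\|\le\sqrt{1-x}$. Thus $|\partial_VK_z|\le C\sqrt{1-x}\,K_z$, and likewise for $K_{z'}$. For both choices of $\psi$, the product $(1-x)|\psi'(x)|$ is bounded by an absolute constant. Combining these facts with \eqref{eq: ibp} and \eqref{eq: lhs}, we get
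$$
|z-z'|\,\E F^p\le C\E\big[F^{p-1}\sqrt{1-x}\,\big]+Cn^{-1/5}(m_{p-5}+n^{-2}).
$$
For the second claim take $p=10$, and use that $1-x\le2\delta$ on the support of $F$. For the first, we have $m_p\le C|z-z'|^{-1}(m_{p-5}+n^{-2})$. Applying this for $p=10,15,20$ and using $|z-z'|\le2\sqrt n$, we obtain $m_{20}\le C|z-z'|^{-3}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop: separated}]
Give an eigenvalue $\lambda$ the weight
$$
\frac1{\pi r^2}\operatorname{area}\{|z|<\sqrt n:\ \cI_z\text{ holds and }\lambda_z=\lambda\}\in[0,1].
$$
By Lemma~\ref{lem: isolated} and Fatou's lemma, the expected total weight is at least $(1-101r^2)n$ for large $n$. So in expectation at most $202r^2n$ eigenvalues have weight below $1/2$. We discard them.

If $\lambda_z\ne\lambda_{z'}$, then $|z-z'|\ge9r$. Integrate Lemma~\ref{lem: pair} over $z$ and $z'$. Among the remaining eigenvalues, the expected number of pairs with $x\ge1/25$ is at most $Cn$. The expected number of pairs with $x\ge1-\delta$ is at most
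$$
Cn\int_\C\min(\sqrt\delta,|y|^{-3})\,d^2y\le Cn\delta^{1/6}.
$$
Discard the members of the latter pairs. Choosing first $r$ and then $\delta$ small, we conclude by Markov's inequality.
\end{proof}

\section{Proof of Theorems~\ref{thm: gumbel} and~\ref{thm: real}}\label{s: proof}

Fix $m\ge1$, and let $2\log n-C\le s\le C\log n$. Let $\cV_i(s)$ be the event that some unit eigenvector of $G$ has $n|v_i|^2\ge s$. We will estimate $\P(\cV_1(s)\cap\dots\cap\cV_m(s))$. Throughout, $D$ is a large constant, so that errors $O(n^{-D})$ are much smaller than $e^{-ms}$.

\subsection{Random directions}

Independently of the matrix, choose uniformly random disjoint $k$-subsets $I_1,\dots,I_m$ of $[n]$. Let $g_a$ be independent standard Gaussian vectors supported on $I_a$, and put $u_a=g_a/\|g_a\|_2$. Conditioning on these vectors, we may apply Proposition~\ref{prop: invariance} to $(u_a)$ and $(e_a)$. Let $\cF$ be generated by the matrix and the sets $I_a$. Given $\cF$, the vectors $u_a$ are independent.

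We drop the index $a$ and fix a matrix in $\cK$. By Hoeffding's inequality for sampling without replacement, for fixed numbers $|c_j|\le L/n$, w.o.p.
$$
\frac nk\sum_{j\in I}c_j=\sum_jc_j+O(L\rho^2).
$$
Also $\|g\|_2^2/k=1+O(L\rho^2)$ w.o.p. We draw two consequences.

First, put $Z_w=\sqrt{n/k}\,\ip gw$. Given $\cF$, these variables are jointly Gaussian. For any fixed family of polynomially many unit vectors with $\|w\|_\infty\le L/\sqrt n$, w.o.p.
\begin{equation}\label{eq: Z}
\E[\overline{Z_w}Z_{w'}\mid\cF]=\ip w{w'}+O(L\rho^2),\qquad n|\ip uw|^2=|Z_w|^2+O(L\rho^2).
\end{equation}

Second, if the columns of a fixed matrix $B$ have norms at most $L/\sqrt n$, then \eqref{eq: gauss} gives $\sqrt n\|Bu\|_2\le L(\|B\|_\HS+\rho)$ w.o.p. Note that $f_u(z)=n\|H(z,\eta_6)(0,u)\|_2^2$. Apply the last bound to the right halves of the matrices $H$ and of their differences, on a fine net of $\D$. We obtain that w.o.p., for all $z,z'\in\D$,
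\begin{equation}\label{eq: f}
f_u(z)\le n\,u^*R(z,\eta_5)u\le L,\qquad|f_u(z)-f_u(z')|\le L\big(d(z,z')+\rho\big).
\end{equation}

By Markov's inequality, an event of negligible probability has conditional probability at most $n^{-D}$ given $\cF$, outside another event of negligible probability. So we may use \eqref{eq: Z} and \eqref{eq: f} freely in conditional estimates.

\subsection{Upper bounds}

Consider the boxes
\begin{align*}
\cQ_1(s)&=[\tfrac12,\infty)\times\R\times[s,\infty),\\
\cQ_2(s)&=[\ell^{-3},\infty)\times\R\times\{s\},\\
\cQ_3(s)&=[\tfrac12,\infty)\times[1+\sqrt\rho,\infty)\times[s,\infty).
\end{align*}
We work with $G^\circ$ and put $p_i=\P(\cE_{G^\circ}(u,\cQ_i^+)\mid\cF)$. The following bounds hold outside an event of probability $O(n^{-D})$.

Take $j$ from Proposition~\ref{prop: structure}(i). Let $\zeta\in\D$ belong to a set of polynomial size that is determined by the matrix. Let $w_i$, fewer than $j$ in number, be the right singular vectors at $\zeta$ with singular values at most $\eta_5$. By Lemma~\ref{lem: basic}(iv), \eqref{eq: Z} and \eqref{eq: f}, we have $f_u(\zeta)\le\sum_i|Z_{w_i}|^2+L\rho^2$. Given $\cF$, this sum is stochastically dominated by $(1+L\rho^2)\chi^2_{2j}/\beta$. Hence
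\begin{equation}\label{eq: point}
\P\{f_u(\zeta)\ge s-1\mid\cF\}\le Le^{-\beta s/2}.
\end{equation}
Lemma~\ref{lem: cover} provides a $(1/L)$-net of $\D$ in the metric $d$ with at most $Ln$ points. Together with \eqref{eq: f} and \eqref{eq: point}, it gives
\begin{equation}\label{eq: crude}
p_i\le Lne^{-\beta s/2},\qquad i=1,2,3 .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm: real}]
If $v$ is a unit eigenvector for $\lambda$, then $vv^*\preceq R(\lambda,\eta)$. So, when $G\in\cK$,
\begin{equation}\label{eq: V in E}
\cV_a(s)\subset\cE_G(e_a,\cQ_1(s)).
\end{equation}
Proposition~\ref{prop: invariance} and \eqref{eq: crude} give $\P(\cV_1(s))\le Lne^{-s/2}$. The union bound over coordinates gives $\P\{M_n\ge s\}\le Ln^2e^{-s/2}$, which proves the theorem.
\end{proof}

From now on $\beta=2$. Suppose that $\mathbf x_u(z)\in\cQ_i^+$. Then $z\in\Lambda$ by \eqref{eq: trace small}. So $d(z,\zeta)\le4\rho$ for a point $\zeta$ as in Proposition~\ref{prop: structure}(ii). The values of $f_u$ and of $\tr R(\cdot,\eta_6)$ at $z$ and $\zeta$ differ by at most $L\rho$. By \eqref{eq: point}, the points $\zeta\in\cZ$ contribute at most $L|\cZ|e^{-s}$ to $p_i$.

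If $\zeta$ is a regular eigenvalue with unit eigenvector $v$, then Lemma~\ref{lem: basic}(iv) gives
$$
f_u(\zeta)=|Z_v|^2+O(L\rho^2),\qquad\tr R(\zeta,\eta_6)\le1+L\rho^2 .
$$
This rules out $i=3$. For $i=1$ we must have $|Z_v|^2\ge s-L\rho$, and for $i=2$ we must have $||Z_v|^2-s|\le L\rho$. Given $\cF$, the variable $|Z_v|^2$ is exponential with mean $1+O(L\rho^2)$, and there are at most $n$ regular eigenvalues. Combining this with \eqref{eq: crude}, we get
$$
p_i\le\big(\mathbf 1_{\{i=1\}}+o(1)+W\big)\,ne^{-s},\qquad W=L\min(|\cZ|/n,\,1).
$$
Every fixed moment of $W$ is at most $L\rho=o(1)$. Conditional independence of the $u_a$ and Proposition~\ref{prop: invariance} now give, for $i_1,\dots,i_m\in\{1,2,3\}$,
\begin{equation}\label{eq: upper}
\P\Big(\bigcap_a\cE_G(e_a,\cQ_{i_a}(s))\Big)\le\big(\mathbf 1_{\{i_1=\dots=i_m=1\}}+o(1)\big)(ne^{-s})^m .
\end{equation}

\subsection{The lower bound}

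We return to the matrix $G$. Fix $\e>0$, and suppose that the family in Proposition~\ref{prop: separated} exists. If two standard complex Gaussians have correlation at most $\varrho$ in modulus, then the sum of their squared moduli is dominated by $(1+\varrho)\chi_4^2/2$. So both squared moduli exceed $s$ with probability at most $(1+2s)e^{-2s/(1+\varrho)}$. By \eqref{eq: Z}, we may take $\varrho=1-\delta/3$ for all pairs $Z_v,Z_{v'}$ from the family, and $\varrho=1/4$ for all but $n/\delta$ pairs. Bonferroni's inequality gives
\begin{align*}
\P\Big\{\max_vn|\ip uv|^2\ge s+\rho\,\Big|\,\cF\Big\}
&\ge(1-\e-o(1))\,ne^{-s}-Ln^2e^{-8s/5}-Lne^{-s-\delta s/6}\\
&\ge(1-\e-o(1))\,ne^{-s},
\end{align*}
since $s\ge2\log n-C$. The event on the left implies $\cE_G(u,\cQ)$ for $\cQ=[1,\infty)\times\R\times[s+\rho,\infty)$, and $\cQ^+\subset\cQ_1(s)$. We use conditional independence and Proposition~\ref{prop: invariance}, and recall that $\e$ is arbitrary. This yields
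\begin{equation}\label{eq: lower}
\P\Big(\bigcap_a\cE_G(e_a,\cQ_1(s))\Big)\ge(1-o(1))(ne^{-s})^m .
\end{equation}

\subsection{Completion of the proof of Theorem~\ref{thm: gumbel}}

It remains to pass from approximate eigenvectors to true ones. Let $s'=s+\rho^{1/4}$. We claim that when $G\in\cK$,
\begin{equation}\label{eq: E in V}
\cE_G(e_a,\cQ_1(s'))\subset\cV_a(s)\cup\cE_G(e_a,\cQ_2(s'))\cup\cE_G(e_a,\cQ_3(s')).
\end{equation}
Suppose that $\mathbf x_{e_a}(z)\in\cQ_1(s')$ and that the last two events fail. By \eqref{eq: trace small}, $\s_1(z)<\ell\eta_8$. Join $z$ to an eigenvalue $\lambda$ by a path inside $\{\s_1<\ell\eta_8\}$. Along this path $\tr R(\cdot,\eta_8)\ge\ell^{-3}$, so $f_{e_a}$ never takes the value $s'$. By continuity, $f_{e_a}(\lambda)>s'$.

Since the last event fails, $\tr R(\lambda,\eta_6)<1+\sqrt\rho$. This forces $\s_2(\lambda)\ge\rho^{-1/5}\eta_6$. By Lemma~\ref{lem: basic}(iv), the unit eigenvector $v$ for $\lambda$ satisfies
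$$
n|v_a|^2\ge f_{e_a}(\lambda)-2\ell\rho^{2/5}\ge s .
$$
This proves \eqref{eq: E in V}.

Now combine \eqref{eq: V in E} with \eqref{eq: upper} at the level $s$. Combine \eqref{eq: E in V} with \eqref{eq: upper} and \eqref{eq: lower} at the level $s'$. We obtain
$$
\P(\cV_1(s)\cap\dots\cap\cV_m(s))=(1+o(1))(ne^{-s})^m .
$$
Let $s=2\log n+x$, and let $N$ be the number of $i\in[n]$ for which $\cV_i(s)$ holds. Then $M_n\ge s$ if and only if $N\ge1$. By exchangeability of the coordinates,
$$
\E\,N(N-1)\cdots(N-m+1)=(1+o(1))\,e^{-mx}\qquad\text{for every fixed }m .
$$
Passing to subsequences, we may assume that $x_n$ has a finite limit $x_\infty$ or tends to infinity. In the first case, $N$ converges in law to a Poisson variable with mean $e^{-x_\infty}$. In the second, the inequalities $\E N-\E N(N-1)\le\P\{N\ge1\}\le\E N$ give $\P\{N\ge1\}=(1+o(1))e^{-x}$. In both cases Theorem~\ref{thm: gumbel} follows. \qed

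\end{document}
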